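\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\symm}{\mathfrak{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title[Noncrossing partitions on surfaces]{Noncrossing partitions on surfaces: a skein basis, affine symmetric groups, and disjoint paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the noncrossing partitions of any compact surface with marked boundary points form a basis for the functions on a space of flat bundles with structure supergroup $SL_2\ltimes\QQ^{0|2}$. We use this basis to settle Rhoades's conjecture on skein actions for surfaces: the skein operators satisfy the Coxeter relations of affine symmetric groups, and in general they generate an infinite group. We also decompose the resulting modules for finite symmetric groups. As applications, for graphs on any fixed surface with any fixed number of terminals, we give deterministic polynomial time algorithms that count spanning forests with prescribed connections and that solve the shortest disjoint paths problem.
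\end{abstract}

\maketitle

\section{Introduction}

Rhoades \cite{Rh} made the symmetric group act on the span of the noncrossing partitions of a disk by resolving crossings with skein relations. The simplest of these is the Kauffman bracket relation, and he asked whether the others have a comparable role in topology and algebra. In this paper we answer this question on an arbitrary compact surface $S$ with a nonempty finite set $M$ of marked boundary points. Our construction has three main features.
\begin{enumerate}
\item Noncrossing partitions of $(S,M)$ form a basis of a natural ring of functions, as multicurves do for the $SL_2$-character variety.
\item The skein operators at each boundary circle give an action of an {\it affine} symmetric group.
\item Generating functions for forests and paths in a graph on $S$ can be expanded in a skein basis in polynomial time. This separates configurations according to how they connect the marked points.
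\end{enumerate}

Let us make these statements precise. A noncrossing partition of $(S,M)$ is a subsurface $F$, whose components are its blocks (Definition~\ref{def-nc}). Let $G=SL_2\ltimes\QQ^{0|2}$ be the group of volume preserving affine maps of a plane with two anticommuting coordinates. Let $\OO(S,M)$ be the ring of functions of a flat $G$-bundle of such planes over $S$, together with a point in the fiber over each marked point. We attach to $F$ a Berezin integral $f_F\in\OO(S,M)$, which is the delta function of the condition that these points extend to a flat section over $F$.

\begin{theorem}\label{basis}
The functions $f_F$, where $F$ ranges over the noncrossing partitions of $(S,M)$, form a basis of $\OO(S,M)$.
\end{theorem}

The corresponding theorem for multicurves and $SL_2$ is classical \cite{Bu,PS,FG}. For the disk, Rhoades's module has been realized with fermions by Kim and Rhoades \cite{KR}, with flag varieties by Patrias, Pechenik, and Striker \cite{PPS}, and inside the span of matchings by Kim \cite{Kim}. Our local relation (Lemma~\ref{six}) is Kenyon and Wilson's rule for groves \cite{KW1}, and its Grassmann form appears in work of Caracciolo, Sokal, and Sportiello \cite{CSS}. We will see that Rhoades's relations are this rule taken modulo singletons. Reading \cite{Re} has also used subsurfaces as blocks, with different conventions, in order to study lattices.

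For each pair of consecutive marked points $p,p'$, Rhoades described an operator $\tau_p$ on a space $V(S,M)$ of pictures on $S$. He conjectured that these operators define an action of a product of symmetric groups \cite[Conjecture 9.3]{Rh}. His description is informal, and we make it precise in Section~\ref{Symmetric}.

\begin{theorem}\label{action}
Suppose that the boundary circles of $S$ carry $m_1,\dots,m_d\geq 3$ marked points.
\begin{enumerate}
\item The $\tau_p$ satisfy the Coxeter relations of $\widetilde\symm_{m_1}\times\cdots\times\widetilde\symm_{m_d}$ on $V(S,M)$. In particular, omitting one operator on each circle gives an action of $\symm_{m_1}\times\cdots\times\symm_{m_d}$.
\item For the annulus with $m_1=m_2=3$, the $\tau_p$ generate an infinite group.
\end{enumerate}
\end{theorem}

Thus the conjecture is false when all of the $\tau_p$ are used, and it is true after the omission in (1). Theorem~\ref{module} decomposes the span of the singleton-free noncrossing partitions under the finite symmetric groups. The flag shapes of the disk are replaced by the shapes with $\lambda_3\leq1$.

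Our applications concern an undirected graph $\Gamma$, with $N$ vertices and edges in total, given with an embedding in a closed surface of Euler genus $\gamma$. The terminals below may be any vertices of $\Gamma$. A {\it grove} is a spanning forest in which each tree contains a terminal. Its weight is the product of its edge weights.

\begin{theorem}\label{forests}
Given rational edge weights, $k$ terminals, and a set partition $\sigma$ of the terminals, the total weight of the groves inducing $\sigma$ can be computed deterministically in time $N^{O(\gamma+k)}$ times a polynomial in the bit length of the weights.
\end{theorem}

Kenyon and Wilson computed these sums for planar graphs with all terminals on one face \cite{KW1}. Using Kenyon's $SL_2$-Laplacian \cite{K1}, they also treated the case where one terminal lies on a second face, and some further small configurations \cite{KW2}. Our new ingredient is the odd part of $G$.

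\begin{theorem}\label{paths}
Given positive integer edge lengths $\ell_e$ and $k$ pairs of distinct terminals, one can find $k$ vertex-disjoint paths of minimum total length joining the pairs, or decide that no such paths exist, deterministically in time $N^{O(\gamma+k)}(\sum_e\ell_e)^{O(1)}$. The number of optimal solutions can be computed in the same time.
\end{theorem}

For fixed $k$, the existence of disjoint paths can be decided in polynomial time \cite{RS}. Minimizing their total length is a long-standing problem. There is a randomized algorithm for $k=2$ \cite{BH}, there are algorithms for planar graphs with suitably placed terminals on one or two faces \cite{CS,KS,DIKM}, and there is an algorithm for grids \cite{MMPS}. As far as we know, the problem was open for planar graphs for every $k\geq3$. Theorem~\ref{paths} needs only the classical part of the theory, in which the blocks are curves. Its proof combines Kenyon's idea of separating isotopy classes with an $SL_2$-connection \cite{K2} and Schrijver's idea of listing polynomially many topological types \cite{Sch}.

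{\bf Section~\ref{Background}} fixes notation. In {\bf Section~\ref{Networks}} we construct the functions $f_F$ and show that they span, and in {\bf Section~\ref{Basis}} we show that they are independent. {\bf Section~\ref{Symmetric}} proves Theorem~\ref{action}, and {\bf Section~\ref{Module}} determines the module structure. {\bf Section~\ref{Applications}} contains the algorithms, and {\bf Section~\ref{Closing}} lists some open problems.

\section{Background}\label{Background}

We work in supercommutative $\QQ$-algebras. An {\it odd vector} is a column $x$ with two odd entries $x^1,x^2$. Put
\[
\delta(x):=x^1x^2,\qquad (x,y):=x^1y^2+y^1x^2=\delta(x)+\delta(y)-\delta(x-y).
\]
These elements are even, hence central. For a matrix $h$ with even entries we have $\delta(hx)=\det(h)\delta(x)$. Direct expansion gives
\begin{equation}\label{quartic}
\delta(x)^2=0,\qquad \delta(x)(x,y)=0,\qquad (x,y)(x,z)=-\delta(x)(y,z).
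\end{equation}

The group $G$ consists of the maps $g:x\mapsto hx+\xi$, where $\det h=1$ and $\xi$ is an odd vector. We have $\delta(gx-gy)=\delta(x-y)$. For an odd vector $\zeta$ of free variables, the {\it Berezin integral} $\int d\zeta$ extracts the coefficient of $\zeta^1\zeta^2$. For any polynomial $\varphi$ and any $g\in G$,
\begin{equation}\label{berezin}
\begin{gathered}
\delta(x-y)\varphi(x)=\delta(x-y)\varphi(y),\\
\int d\zeta\,\delta(\zeta-x)\varphi(\zeta)=\varphi(x),\qquad
\int d\zeta\,\varphi(g\zeta)=\int d\zeta\,\varphi(\zeta).
\end{gathered}
\end{equation}

Let $S$ be a compact connected surface, orientable or not, and let $M\subset\partial S$ be finite and nonempty. Choose small disjoint arcs $I_p\subset\partial S$ around the points $p\in M$. Isotopies fix $\partial S$.

\begin{defn}\label{def-nc}
A {\em region} is a compact subsurface $F\subseteq S$ with $F\cap\partial S=\bigcup_p I_p$. Its components are its {\em blocks}, and its {\em frontier} is the closure of $\partial F-\partial S$. A {\em noncrossing partition} of $(S,M)$ is an isotopy class of regions whose frontier has no contractible closed component. A {\em singleton} is a block that is a disk containing exactly one marked point.
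\end{defn}

When $S$ is a disk, these are the usual noncrossing partitions of $M$.

Fix disjoint arcs $a_1,\dots,a_r$, called {\it cuts}, that avoid the $I_p$ and cut $S$ into a disk $D$. Here $r=1-\chi(S)$. Each cut gives two {\it sides} of $D$. Choose a direction across each cut, and attach to $a_j$ a generic element $g_j=(h_j,\xi_j)$ of $G$. The {\it holonomy} $g_\alpha$ of a path $\alpha$ is the composite of the maps $g_j^{\pm1}$ read from its crossings with the cuts. It depends only on the homotopy class of $\alpha$. We write $h_\alpha$ for its linear part.

Attach an odd vector $\eta_p$ to each $p\in M$. We define
\[
\OO(S,M)\subseteq \QQ[SL_2^{\,r}]\otimes\textstyle\bigwedge[\xi_j^1,\xi_j^2,\eta_p^1,\eta_p^2]
\]
to be the subring invariant under $(g_j,\eta_p)\mapsto(gg_jg^{-1},g\eta_p)$ for all $g\in G$.

\section{Networks and skein relations}\label{Networks}

A {\it network} is a finite graph $H$ whose vertex set contains $M$, together with a map to $S$ that fixes $M$ and is transverse to the cuts. Loops, multiple edges, and crossings are allowed. Put $\zeta_p:=\eta_p$ for $p\in M$, and define
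\begin{equation}\label{network}
f_H:=\int\prod_{v\notin M}d\zeta_v\ \prod_{e:u\to v}\delta(\zeta_v-g_e\zeta_u).
\end{equation}
This does not depend on the orientations of the edges. By \eqref{berezin}, it lies in $\OO(S,M)$ and is unchanged by homotopies fixing $M$. It is also unchanged when we contract a non-loop edge with an unmarked endpoint. Every region is a regular neighborhood of an embedded network.

\begin{lemma}\label{well-defined}
If $H$ is embedded with regular neighborhood $F$, then $f_F:=f_H$ depends only on the isotopy class of $F$. It vanishes if the frontier of $F$ has a contractible closed component.
\end{lemma}

\begin{proof}
By reversing contractions we make every marked vertex a leaf joined to an unmarked vertex. Now contract a spanning tree of the unmarked part of each component. A block $B$ then contributes the factor
\begin{equation}\label{block}
\int d\zeta\ \prod_{p\in B\cap M}\delta(\eta_p-g_{\alpha_p}\zeta)\ \prod_i\delta(\zeta-g_{\beta_i}\zeta).
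\end{equation}
Here $\alpha_p$ is a path in $B$ from a base point to $p$, and the $\beta_i$ are a free basis of $\pi_1(B)$.

By \eqref{berezin}, the factor $\delta(\zeta-g_{\beta_i}\zeta)$ allows us to replace any occurrence of $\zeta$ in another factor by $g_{\beta_i}^{\pm1}\zeta$. Thus \eqref{block} is independent of the $\alpha_p$ and is invariant under Nielsen moves on the $\beta_i$. These moves connect all free bases. A change of base point is a change of variable. This proves the first claim.

An innermost contractible frontier curve bounds a disk that is either a block or a hole in a block. In the first case \eqref{block} is $\int d\zeta\,1=0$. In the second case we may take $\beta_1$ to run around the hole, and its factor is $\delta(0)=0$.
\end{proof}

The next identity is the only skein relation we need. For odd vectors $x_1,\dots,x_4$, put $\delta_{ij}:=\delta(x_i-x_j)$ and $\delta_{ijk}:=\delta_{ij}\delta_{jk}$. The latter is symmetric in $i,j,k$ by \eqref{berezin}.

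\begin{lemma}\label{six}
We have $\delta_{13}\delta_{24}=\delta_{123}+\delta_{124}+\delta_{134}+\delta_{234}-\delta_{12}\delta_{34}-\delta_{14}\delta_{23}$.
\end{lemma}

\begin{proof}
Translate so that $x_4=0$, and put
\[
A=\sum_{i<j\leq3}\delta(x_i)\delta(x_j),\qquad
B=\delta(x_1)(x_2,x_3)+\delta(x_2)(x_1,x_3)+\delta(x_3)(x_1,x_2).
\]
The three terms $\delta_{ij}\delta_{k4}$ sum to $2A-B$, and the three terms $\delta_{ij4}$ sum to $A$. By \eqref{quartic} we have $\delta_{123}=\delta_{13}\delta_{23}=A-B$.
\end{proof}

\begin{proposition}\label{span}
The functions $f_F$ of noncrossing partitions span $\OO(S,M)$.
\end{proposition}

\begin{proof}
We first show that the functions of networks span. Their span is a subring, since a product of two of them is the function of the union of the two networks along $M$.

Fix $p_0\in M$. Translation by $-\eta_{p_0}$ belongs to $G$, so setting $\eta_{p_0}=0$ embeds $\OO(S,M)$ in the ring of $SL_2$-invariants of the remaining variables. The invariant tensors of $SL_2$ are spanned by complete contractions \cite{We}. By complete reducibility, this ring is therefore generated by the traces $\tr h_w$ and the pairings $(x,h_wy)$. Here $w$ is a word in the cuts and their inverses, and $x,y$ are among the $\xi_j$ and $\eta_p$. It suffices to obtain these generators from networks.

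A loop spelling $w$, based at an unmarked vertex, has function $\det(1-h_w)=2-\tr h_w$. For the pairings, call the vectors $g_w\eta_p$ {\it points}. With $\eta_{p_0}=0$, the vector $\xi_j=g_j\eta_{p_0}$ is a point. If $y$ is a point, then $h_wy=g_wy-g_w\eta_{p_0}$ is a difference of points. For points $z,z'$ we have
\[
(z,z')=\delta(z-\eta_{p_0})+\delta(z'-\eta_{p_0})-\delta(z-z').
\]
Each term on the right is the function of a network with one edge. Hence networks span.

Now put a network in general position. Near each crossing, subdivide the two edges to create four vertices in cyclic order, and apply Lemma~\ref{six}. All six terms can be drawn without crossings in a small disk. Doing this at every crossing writes $f_H$ as a signed sum of functions of embedded networks. Lemma~\ref{well-defined} completes the proof.
\end{proof}

\section{The skein basis}\label{Basis}

We prove independence by cutting $S$ open and finding leading monomials.

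Let $F$ be a noncrossing partition, drawn so that it meets $a_j$ transversely in $n_j$ intervals. Its pieces in $D$ are disks. They meet $\partial D$ in intervals, which we call {\it sites}: the arcs $I_p$, and $n_j$ intervals on each side of $a_j$. We divide the sites into {\it groups}. The sites on one side of a cut form an {\it affine} group, and each $I_p$ alone forms a {\it marked} group. Number the groups $1,2,\dots$ around $\partial D$, and order the sites accordingly.

The pieces of $F$ define a noncrossing set partition $\pi$ of the sites. We call such a pair $(n,\pi)$ a {\it diagram}, and we put $|n|=\sum n_j$. Every diagram glues to a region, whose function we denote by $f_{n,\pi}$. A diagram is {\it reduced} if no affine site is a singleton of $\pi$ and no block of $\pi$ contains two sites of one group.

\begin{lemma}\label{reduce}
Any diagram of a noncrossing partition can be made reduced by isotopies, each of which lowers one $n_j$ by one.
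\end{lemma}

\begin{proof}
Suppose that two sites of one group lie in the same block, and choose such a pair as close together as possible. Since $\pi$ is noncrossing, any site between them is a singleton. Thus a diagram that is not reduced has an affine singleton, or has two consecutive sites of one group in the same block. In either case a frontier arc bounds an empty bigon with a cut, and we push it across.
\end{proof}

Give each affine group $c$ two even variables $u_c,v_c$ and an odd variable $\theta_c$. For a site $s$, put
\[
\varphi_s(\zeta):=\begin{cases}
\psi_c(\zeta):=\theta_c+u_c\zeta^1+v_c\zeta^2&\text{if $s$ lies in the affine group $c$,}\\
\delta(\eta_p-\zeta)=\eta_p^1\eta_p^2+\eta_p^2\zeta^1-\eta_p^1\zeta^2+\zeta^1\zeta^2&\text{if $s=I_p$.}
\end{cases}
\]
For a set partition $\pi$ of the sites, let $B(s)$ be the block containing $s$, and define
\begin{equation}\label{phi}
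\varphi_\pi:=\int\prod_{B\in\pi}d\zeta_B\ \prod_s\varphi_s(\zeta_{B(s)}),
\end{equation}
where the product over sites is taken in order. Give $u_c,v_c,\theta_c$ the weights $-c,c,0$. If $I_p$ is group number $c$, give $\eta_p^2$ and $\eta_p^1$ the weights $-c$ and $c$. The next lemma holds for any arrangement of affine and marked groups around a disk.

\begin{lemma}\label{monomial}
If $\pi$ is reduced, then $\varphi_\pi$ has a unique monomial of largest weight. This monomial determines the sizes of the groups and the partition $\pi$.
\end{lemma}

\begin{proof}
A term in the integral over $\zeta_B$ selects a site of $B$ to supply $\zeta^1$ and a site of $B$ to supply $\zeta^2$. If these sites lie in groups $c$ and $c'$, the term has weight $c'-c$. The sites of $B$ lie in distinct groups, so the weight is largest exactly when the first site of $B$ supplies $\zeta^1$ and the last supplies $\zeta^2$.

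In a block with at least two sites, call the first site an {\it opener}, the last a {\it closer}, and the others {\it middles}. The term of largest weight has a factor $u_c$, $v_c$, or $\theta_c$ for each opener, closer, or middle in an affine group $c$. It has the factor $\eta_p^2$, $\eta_p^1$, $\eta_p^1\eta_p^2$, or $1$ according as $I_p$ is an opener, a closer, a middle, or a singleton.

Suppose that $s<s'$ lie in one affine group, that $s$ is an opener or middle, and that $s'$ is a middle or closer. Then the block of $s$ has a site after the group, and the block of $s'$ has a site before the group. These two blocks cross, which is impossible. Hence each affine group consists of closers, then at most one middle, then openers.

It follows that no $\theta_c$ is repeated, so the monomial is nonzero. It also follows that the monomial determines the number of sites and the role of each one. The roles determine $\pi$, because each middle or closer belongs to the most recently opened block that is not yet closed.
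\end{proof}

We now choose special holonomies. Suppose that $g_j$ transports from the side $c$ of $a_j$ to the side $c'$. Invert the even variables, and define elements of $G$ by
\[
A(\zeta)=\big(\psi_c(\zeta),\,u_c^{-1}\zeta^2\big),\qquad
A'(\zeta)=\big(v_{c'}^{-1}\zeta^1,\,\psi_{c'}(\zeta)\big).
\]
With one further even variable $t$, make the substitution
\begin{equation}\label{substitution}
g_j=(A')^{-1}\circ\operatorname{diag}(t,t^{-1})\circ A\qquad(1\leq j\leq r).
\end{equation}

\begin{proposition}\label{independent}
The functions $f_{n,\pi}$ of reduced diagrams are linearly independent, even after the substitution \eqref{substitution}.
\end{proposition}

\begin{proof}
Put $x=A'\zeta'$ and $y=A\zeta$. Then
\begin{equation}\label{leading}
\delta(\zeta'-g_j\zeta)=(x^1-ty^1)(x^2-t^{-1}y^2)=-t\,\psi_c(\zeta)\psi_{c'}(\zeta')+(\text{lower powers of }t).
\end{equation}
Compute $f_{n,\pi}$ from the network with a vertex for each block of $\pi$, an edge to each marked point, and an edge for each interval on a cut. By \eqref{leading},
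\[
f_{n,\pi}=\pm\, t^{|n|}\varphi_\pi+(\text{lower powers of }t).
\]
Compare monomials first by their degree in $t$ and then by their weight. By Lemma~\ref{monomial}, each $f_{n,\pi}$ has a unique largest monomial, and these monomials are distinct.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{basis}]
Each noncrossing partition has a reduced diagram by Lemma~\ref{reduce}, and it is recovered from that diagram by gluing. Apply Propositions~\ref{span} and~\ref{independent}.
\end{proof}

Independence also shows that the reduced diagram of $F$ is unique. Moreover, every reduced diagram has a nonzero function, so it glues to a noncrossing partition by Lemma~\ref{well-defined}. Thus reduced diagrams are in bijection with noncrossing partitions.

\section{Symmetric group actions}\label{Symmetric}

In this section and the next, each boundary circle carries at least three marked points.

Rhoades's pictures consist of disjoint intervals and circles through marked points, and his circles need not bound subsurfaces. We therefore enlarge our basis. A {\it curve system} is an isotopy class of embedded $1$-manifolds in $S$ whose boundary is the set of endpoints of the $I_p$ and which have no contractible closed component. Let $K(S,M)$ be the span of the curve systems. A $1$-manifold with a contractible closed component is read as $0$. A {\it singleton} is an arc parallel to some $I_p$. Taking frontiers identifies $\OO(S,M)$ with a subspace of $K(S,M)$.

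One of Rhoades's pictures becomes a curve system when we split each marked point on a circle in two, double each interval, and draw a singleton at each unused point. He requires circles to contain at least three marked points. However, his relation can shorten an essential triangle to an essential bigon, so we admit the shorter circles as well. He also discards terms with interior loops, and he identifies pictures that differ by full turns of boundary circles. Accordingly, we define $V(S,M)$ to be the quotient of $K(S,M)$ by the systems with a closed component and by these identifications.

Let $p,p'$ be consecutive marked points. We attach a small rectangle to $S$ along a boundary segment containing $I_p$ and $I_{p'}$, and we identify the enlarged surface with $S$. The rectangle has inner sites $\bar p,\bar p'$ and outer sites $p,p'$. Any noncrossing partition of these four sites acts on $K(S,M)$ by gluing on its frontier. Define
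\begin{equation}\label{local}
s_p:=[p\bar p\bar p'\,|\,p']+[p'\bar p\bar p'\,|\,p]+[pp'\bar p\,|\,\bar p']+[pp'\bar p'\,|\,\bar p]-[p\bar p\,|\,p'\bar p']-[pp'\,|\,\bar p\bar p'].
\end{equation}
By Lemma~\ref{six}, this is the resolution of the crossing $[p\bar p'\,|\,p'\bar p]$. In particular, when $S$ is a disk, $s_p$ acts on $\OO(S,M)$ by exchanging $\eta_p$ and $\eta_{p'}$.

\begin{lemma}\label{coxeter}
The $s_p$ satisfy the affine Coxeter relations on $K(S,M)$.
\end{lemma}

\begin{proof}
Operators with disjoint supports commute. Each remaining relation involves two or three consecutive points. Consider a rectangle with that many marked points on its top and on its bottom, partitioned into vertical bands, and apply both sides of the relation at the top. The two resulting functions agree, since the operators permute the variables $\eta_p$. By Theorem~\ref{basis}, the two linear combinations of partitions of the rectangle agree. Gluing this identity to $S$ proves the relation.
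\end{proof}

Suppose that $p$ is a singleton. Then the fourth term of \eqref{local} vanishes, the second cancels the fifth, and the third cancels the sixth. So $s_p$ moves the singleton to $p'$ and moves the curves at $p'$ to $p$. The case where $p'$ is a singleton is symmetric, and singletons elsewhere are unaffected. Thus $s_p$ never lowers the number of singletons.

Let $\bar s_p$ be the part of $s_p$ that preserves this number. Define $\tau_p:=\bar s_p$ on systems in which $p$ or $p'$ is a singleton, and $\tau_p:=-\bar s_p$ on all other systems. In the second case,
\[
\tau_p=[p\bar p\,|\,p'\bar p']+[pp'\,|\,\bar p\bar p']-[pp'\bar p\,|\,\bar p']-[pp'\bar p'\,|\,\bar p],
\]
with the terms that create singletons deleted. This is Rhoades's four-term relation together with its degenerations \cite[Definition 3.2]{Rh}. When $p$ and $p'$ are adjacent blockmates in the disk, the second term vanishes and the formula gives $-1$, as in his definition.

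\begin{proof}[Proof of Theorem~\ref{action}]
The $\bar s_p$ are the associated graded operators of the $s_p$, so they satisfy the Coxeter relations. They act on the set of singletons by transpositions. The extra signs cancel in $\tau_p^2$, and they agree on the two sides of a commutation relation. Each side of a braid relation exchanges every pair among three points once. It therefore acquires the sign $(-1)^{\binom j2}$, where $j$ of the three points are not singletons. Hence the $\tau_p$ satisfy the Coxeter relations on $K(S,M)$.

These operators preserve the span of the systems with a closed component, and they commute with full turns of boundary circles. So they descend to $V(S,M)$, which proves (1).

For (2), let $p_1,p_2,p_3$ be the points on one circle of the annulus, with indices read modulo $3$. Write $\tau_i=\tau_{p_i}$. Let $D_i$ be the picture made of three intervals: a short one from $p_i$ to $p_{i+1}$, a fixed short one on the other circle, and one joining the two remaining points. The winding of the last interval is immaterial in $V(S,M)$. The pictures $D_1,D_2,D_3$ are distinct, and the two-term relation gives
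\[
\tau_iD_i=-D_i,\qquad \tau_iD_j=D_j+D_i\quad(j\neq i).
\]
The vector $E=D_1+D_2+D_3$ is fixed by each $\tau_i$, while $\tau_3\tau_1\tau_2\tau_1D_3=D_3+2E$. Thus $\tau_3\tau_1\tau_2\tau_1$ has infinite order.
\end{proof}

The calculation in (2) involves only intervals and creates no loops or bigons. It therefore does not depend on how we completed Rhoades's definition.

\section{Module structure}\label{Module}

Omit one operator on each boundary circle, and choose the cuts so that they end in the corresponding gaps between marked points. The marked points of each circle are then consecutive on $\partial D$.

Let $V_0$ be the quotient of $\OO(S,M)$ by the span of the noncrossing partitions with a singleton. The group $\symm_{m_1}\times\cdots\times\symm_{m_d}$ acts on $V_0$ by the operators $\tau_p=-s_p$. These operators create no new intersections with the cuts. By Lemma~\ref{reduce}, they preserve the filtration of $V_0$ by the vectors $n$ of reduced diagrams, ordered componentwise. By complete reducibility, $V_0\cong\bigoplus_n\gr_nV_0$, and each summand is finite dimensional.

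Let $L_a$ be the irreducible representation of $SO_3$ of dimension $2a+1$. For a partition $\lambda$, put
\[
L(\lambda):=\begin{cases}
L_{\lambda_1}&\text{if }\lambda_2=0,\\
L_{\lambda_1-\lambda_2}\oplus L_{\lambda_1-\lambda_2+1}&\text{if }\lambda_2\geq1\text{ and }\lambda_3\leq1,\\
0&\text{if }\lambda_3\geq2.
\end{cases}
\]

\begin{theorem}\label{module}
The multiplicity of the irreducible $S^{\lambda^{(1)}}\otimes\cdots\otimes S^{\lambda^{(d)}}$ in $\gr_nV_0$ is
\[
\dim\Big(\bigotimes_{i=1}^dL(\lambda^{(i)})\otimes\bigotimes_{j=1}^rL_{n_j}^{\otimes2}\Big)^{SO_3}.
\]
\end{theorem}

For the disk, this says that each flag shape $(k,k,1^{m-2k})$ occurs once and that no other shape occurs, in agreement with \cite[Proposition 5.2]{Rh}.

\begin{proof}
Fix $n$, and now treat each $I_p$ as an affine group of size one, with variables $u_p,v_p,\theta_p$. Let $P$ be the span of all noncrossing partitions of the sites. We identify $P$ with the ring $\OO$ of the disk $D$ in which every site is marked.

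Gluing gives a surjection $P\to\gr_nV_0$ that carries $-s_p$ to $\tau_p$. Its kernel is spanned by the partitions that are not reduced in the present sense. The map $\pi\mapsto\varphi_\pi$ has the same kernel, by Lemma~\ref{monomial} and the identities $\int d\zeta\,\psi_c=0$ and $\psi_c^2=0$. By \eqref{berezin}, this second map is
\[
f\longmapsto\int\prod_sd\eta_s\ \Big(\prod_s\varphi_s(\eta_s)\Big)f.
\]
The $\varphi_s$ anticommute, so it carries $-s_p$ to the exchange of the variables of $p$ and $p'$. Thus $\gr_nV_0$ is the span $\Phi$ of the $\varphi_\pi$, with the symmetric groups permuting variables.

Choose a composition $\mu^{(i)}$ of each $m_i$. The polynomials in $\Phi$ are linear in each triple $(u_p,v_p,\theta_p)$. By polarization, the invariants of the Young subgroup in $\Phi$ are isomorphic to the image of $\Phi$ when the variables within each part are identified. This identification merges each part into one affine group. By Lemma~\ref{monomial}, the dimension of the image is the number of reduced partitions for the merged groups.

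Taking frontiers turns these partitions into the noncrossing perfect matchings of the doubled sites that have no arc inside a group. By the classical basis of $SL_2$-invariants, their number is
\[
\dim\Big(\bigotimes_{i,a}L_{\mu^{(i)}_a}\otimes\bigotimes_jL_{n_j}^{\otimes2}\Big)^{SO_3}.
\]

Let $\epsilon$ be the ring homomorphism that sends the complete symmetric function of degree $a$ to the character $y^a+y^{a-1}+\cdots+y^{-a}$ of $L_a$. By the Jacobi--Trudi identity, it remains to show that $\epsilon$ sends the Schur function $s_\lambda$ to the character of $L(\lambda)$. The characters of the $L_a$ have generating function
\[
\frac{1+t}{(1-yt)(1-y^{-1}t)},
\]
so $\epsilon(s_\lambda)$ is the hook Schur function $s_\lambda(y,y^{-1}/1)$. By \cite{BR}, this vanishes when $\lambda_3\geq2$. When $\lambda_2\geq1$ and $\lambda_3\leq1$, it factors as
\[
(1+y)(1+y^{-1})\,s_{(\lambda_1-1,\lambda_2-1)}(y,y^{-1}),
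\]
which is the character of $L_{\lambda_1-\lambda_2}\oplus L_{\lambda_1-\lambda_2+1}$.
\end{proof}

\section{Applications to forests and paths}\label{Applications}

Let $\Gamma$ be as in the introduction, and let $M$ be its set of $m$ terminals. At each terminal, remove from an incident face a small open disk whose boundary touches $\Gamma$ only at that terminal. This gives a marked surface $(S,M)$ with $r=\gamma+m-1$.

After adding auxiliary edges to make the embedding cellular, a tree--coforest decomposition produces a system of cuts in polynomial time, with each cut crossing each edge at most twice \cite{EN}. The total number $L$ of crossings between $\Gamma$ and the cuts is then at most $2rN$.

We make the substitution \eqref{substitution} throughout. All of our functions then become Laurent polynomials in $4r+1$ even variables and polynomials in $2r+2m$ odd variables. We use two computational facts.

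\begin{enumerate}
\item[(A)] The reduced diagrams with $|n|\leq L$ can be listed in time $N^{O(r+m)}$. Indeed, the proof of Lemma~\ref{monomial} recovers a diagram from three counts for each side of a cut and one role for each marked point. There are at most $4^m(L+1)^{6r}$ such data.
\item[(B)] The integrals below can be expanded in monomials in time $N^{O(r+m)}$, up to a polynomial factor for the sizes of the weights or lengths. Indeed, each integrand is either a product of odd linear forms or the exponential of a quadratic form in odd variables. The coefficient of each of the $2^{2r+2m}$ odd monomials is therefore a determinant or a Pfaffian of polynomial size. Its entries have polynomially bounded degree in $O(r+1)$ even variables, so it can be found by evaluation and interpolation.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{forests}]
Let $w_e$ be the edge weights, and let $w(H)$ be the weight of a spanning subgraph $H$. Since $\delta(x)^2=0$, we have
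\begin{equation}\label{gaussian}
Z:=\int\prod_{v\notin M}d\zeta_v\ \exp\Big(\sum_{e:u\to v}w_e\,\delta(\zeta_v-g_e\zeta_u)\Big)=\sum_Hw(H)f_H,
\end{equation}
where $H$ ranges over all spanning subgraphs of $\Gamma$. Each $H$ is an embedded network that crosses the cuts at most $L$ times. By Lemmas~\ref{well-defined} and~\ref{reduce},
\[
Z=\sum_Fc_Ff_F,
\]
where $F$ ranges over the noncrossing partitions whose reduced diagram has $|n|\leq L$. Here $c_F$ is the total weight of the spanning subgraphs with regular neighborhood isotopic to $F$.

By (A) and (B), we can expand $Z$ and all of these $f_F$ in monomials. By Proposition~\ref{independent}, the resulting linear system, which has size $N^{O(r+m)}$, determines the numbers $c_F$.

A spanning subgraph is a grove inducing $\sigma$ exactly when all blocks of its neighborhood are disks that contain marked points and partition them as $\sigma$ does. This condition can be read from the diagram of $F$. We add the corresponding $c_F$.
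\end{proof}

The proof computes more than the theorem states, since it gives the weight of every isotopy type of grove.

For paths we set all $\theta_c=0$, so that $g_j=h_j$. We replace each edge factor in \eqref{network} by its bilinear part
\[
\kappa_e:=-(\zeta_v,h_e\zeta_u).
\]
By \eqref{quartic},
\begin{equation}\label{contract}
\begin{gathered}
\int d\zeta\,(x,\zeta)(\zeta,y)=-(x,y),\qquad \int d\zeta\,(\zeta,h\zeta)=\tr h\quad(h\in SL_2),\\
\kappa_e^2=-2\delta(\zeta_u)\delta(\zeta_v),\qquad \kappa_e^3=0.
\end{gathered}
\end{equation}

A {\it multicurve} is an isotopy class of embedded $1$-manifolds $C\subset S$ with $\partial C=M$ and with no contractible closed component. Put
\[
f^\circ_C:=\prod_{\text{arcs }\alpha:p\to q}\big(-(\eta_q,h_\alpha\eta_p)\big)\prod_{\text{loops }\beta}(-\tr h_\beta).
\]
Removing bigons puts $C$ in a position where its pieces in $D$ form a reduced diagram $(n,\pi)$ with $\pi$ a perfect matching. The following independence statement is classical. We include a proof because we need it after our substitution.

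\begin{lemma}\label{curves}
The functions $f_C^\circ$ of reduced diagrams that are perfect matchings are linearly independent after the substitution \eqref{substitution} with all $\theta_c=0$.
\end{lemma}

\begin{proof}
Place a vertex on each piece of $C$ in $D$. By \eqref{contract}, $f^\circ_C$ is the integral of the product of the $\kappa_e$ over the resulting network. The leading term in \eqref{leading} is bilinear when the $\theta_c$ vanish. A perfect matching has only openers and closers, so its monomial in Lemma~\ref{monomial} uses only the terms of the $\varphi_s$ that are linear in $\zeta$. Hence $f_C^\circ$ has the same largest monomial as $f_{n,\pi}$, and these monomials are distinct.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{paths}]
Here $m=2k$, and we may delete the loops of $\Gamma$. Let $z$ be a new even variable. Let $Y$ be the part of
\[
\int\prod_{v\notin M}d\zeta_v\ \exp\Big(\sum_{v\notin M}\delta(\zeta_v)+\sum_ez^{\ell_e}\kappa_e\Big)
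\]
that has degree one in each $\eta_p$.

Expand the exponential. Each edge is used zero, one, or two times. A term survives only if it has degree two in every unmarked $\zeta_v$ and degree one at every terminal. So the surviving terms are indexed by vertex-disjoint unions of three kinds of pieces: paths joining all terminals in pairs, cycles, and doubled edges. Each unused vertex is absorbed by its factor $\delta(\zeta_v)$.

By \eqref{contract}, such a configuration contributes
\[
z^{\text{total length}}\,(-1)^{\#\text{doubled edges}}\,(-2)^{\#\text{contractible cycles}}\,f^\circ_C,
\]
where doubled edges count twice toward the length. Here $C$ is the union of the paths and the noncontractible cycles. Since these are vertex-disjoint in an embedded graph, $C$ is a multicurve, and it crosses the cuts at most $L$ times. Thus
\[
Y=\sum_Cc_C(z)f_C^\circ,
\]
summed over reduced diagrams that are perfect matchings and have $|n|\leq L$.

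We compute $Y$ by (B), with $z$ as one more interpolation variable of degree at most $2\sum_e\ell_e$. We list the diagrams by (A), and we compute each $f_C^\circ$ by multiplying $2\times2$ matrices. By Lemma~\ref{curves}, solving a linear system gives all of the $c_C(z)$.

Let $c(z)$ be the sum of the $c_C(z)$ over those $C$ that have no closed component and that pair the terminals as required. The configurations counted by $c(z)$ consist of a solution of the disjoint paths problem, together with any contractible cycles and doubled edges. Each solution occurs on its own with coefficient $+1$, and any extra piece strictly increases the exponent of $z$. Hence $c(z)=0$ if there is no solution. Otherwise the lowest term of $c(z)$ is
\[
(\text{number of optimal solutions})\cdot z^{\text{minimum total length}}.
\]
To find a solution, examine the edges in turn, and delete an edge whenever doing so leaves the minimum unchanged. The remaining edges form an optimal solution.
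\end{proof}

For lengths written in binary, Theorem~\ref{paths} gives a $(1+\varepsilon)$-approximation in time $N^{O(\gamma+k)}\varepsilon^{-O(1)}$, up to a polynomial factor in the input size. Guess the greatest length $W$ of an edge in an optimal solution, delete all longer edges, and round the remaining lengths up to multiples of $\varepsilon W/N$.

\section{Closing Remarks}\label{Closing}

Theorem~\ref{module} describes the module before interior loops are discarded and full turns are identified, and it uses only the finite symmetric groups.

\begin{problem}
Find the composition factors of Rhoades's quotient $V(S,M)$ under the affine symmetric groups, or under $\symm_{m_1}\times\cdots\times\symm_{m_d}$.
\end{problem}

The proof of Proposition~\ref{span} uses a marked point to remove the odd translations, and the proof of Proposition~\ref{independent} uses the boundary to cut the surface open.

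\begin{problem}
Is there an analog of Theorem~\ref{basis} for closed surfaces?
\end{problem}

Finally, the factor $\kappa_e$ is symmetric in the two ends of $e$, so our method does not apply to directed graphs. It also encodes lengths as exponents.

\begin{problem}
Extend Theorem~\ref{paths} to directed planar graphs, or to exact optimization with lengths written in binary.
\end{problem}

\end{document}
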